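\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\no}{\noindent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Basins of attraction have connected boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We prove that every Runge Fatou--Bieberbach domain in $\C^k$ has connected boundary. This applies to the basin of an attracting fixed point of an arbitrary holomorphic automorphism, and to every uniformly attracting non--autonomous basin. More generally, let $\Omega$ be a Runge domain in a Stein manifold on which all bounded plurisubharmonic functions are constant. We show first that $\partial\Omega$ is connected, and stays connected when a closed subset with Stein complement is removed from it. Second, if $\Omega\subset\C^k$ and $\partial\Omega$ is laminated by complex hypersurfaces, then the generic leaf is dense. The proof attaches to a disconnected boundary a branched covering with group $\Z_3*\Z_3$, and then counts holomorphic functions on this covering.
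\end{abstract}
\maketitle

\section{Introduction}

\no Let $\{F_n\}$ be a sequence of holomorphic automorphisms of $\C^k$, $k\ge2$, and write $F(n)=F_n\circ\cdots\circ F_1$. Suppose that there is a constant $D<1$ such that
\begin{equation}\label{upper}
\|F_n(z)\|\le D\|z\|
\end{equation}
for all $n$ and all $z$ in the unit ball. The non--autonomous basin of attraction of this sequence is the domain
\[
\Omega_{\{F_n\}}=\{z\in\C^k: F(n)(z)\to0\text{ as }n\to\infty\}.
\]
When all the maps are equal, the basin is biholomorphic to $\C^k$ by Rosay--Rudin \cite{RR}. Bera--Verma \cite{BV} reached the same conclusion whenever there is also a uniform lower bound $\|F_n(z)\|\ge C\|z\|$ with $C>0$, and thereby proved Bedford's conjecture on stable manifolds. We call such sequences \emph{uniformly attracting}. Without the lower bound, Forn\ae ss \cite{F} showed that the basin may be a {\it Short} $\C^k$, i.e., an increasing union of biholomorphic balls whose Kobayashi metric vanishes but which carries a non--constant bounded plurisubharmonic function. Further results on the complex structure of these basins can be found in \cite{BPV}, \cite{FP} and \cite{BT}.

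\medskip

\no Much less is known about the way a basin sits in $\C^k$. For a polynomial H\'enon map, Bedford--Smillie \cite{BS} proved that the boundary of every attracting basin is the forward Julia set, and that the stable manifold of any saddle point is dense in it; see also Forn\ae ss--Sibony \cite{FS}. In particular the boundary is connected. These arguments use the Green function and saddle points, which are not at our disposal for a general automorphism or for a sequence of automorphisms.

\medskip

\no In that generality, the known results mostly display flexibility. The boundary of a Fatou--Bieberbach domain can be $C^\infty$--smooth (Stens\o nes \cite{St}), and so can that of a basin which is a {\it Short} $\C^2$ (Bera--Pal--Verma \cite{BPV}). The boundary of a Fatou--Bieberbach domain in $\C^2$ can have Hausdorff dimension $4$ (Peters--Wold \cite{PW}). Infinitely many disjoint Fatou--Bieberbach domains can share one boundary, and a single one can contain any countable family of proper subvarieties (Wold \cite{W1}). Among the few restrictions is the lower bound $2k-1$ for the dimension of the boundary of a Runge Fatou--Bieberbach domain \cite{PW}. Our aim is to establish a global restriction which holds in every dimension and requires no regularity.

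\begin{thm}\label{thm1}
Let $\Omega\subset\C^k$ be a Runge Fatou--Bieberbach domain. Then $\partial\Omega$ and $\C^k\setminus\Omega$ are connected. In particular, this is true for the basin of an attracting fixed point of any holomorphic automorphism of $\C^k$, and for the basin of any uniformly attracting sequence.
\end{thm}

\no For a \emph{bounded} domain of holomorphy in $\C^k$, $k \ge 2$, connectedness of the boundary follows from the Hartogs extension theorem; see Izzo \cite{I}, and Andrist \cite{A} for generalizations. For unbounded domains it is false, even for convex ones, as the strip $\{0<\re z_1<1\}$ shows. Thus the complex structure of $\Omega$ has to enter the proof.

\medskip

\no The property of $\C^k$ that we use is exactly the one that a {\it Short} $\C^k$ lacks. Following \cite{AS}, call a connected complex manifold \emph{parabolic} if every plurisubharmonic function on it that is bounded above is constant. A domain $\Omega$ in a Stein manifold $X$ will be called \emph{Runge} if the $\Ocal(X)$--convex hull of every compact subset of $\Omega$ lies in $\Omega$. For Stein domains this is equivalent to the density of $\Ocal(X)$ in $\Ocal(\Omega)$. The empty set counts as connected. Our main result is:

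\begin{thm}\label{thm2}
Let $\Omega$ be a parabolic Runge domain in a Stein manifold $X$. Then $\partial\Omega$ is connected. Moreover, $\partial\Omega\cap X'$ is connected for every Stein open set $X'$ with $\Omega\subset X'\subset X$.
\end{thm}

\no Neither hypothesis on $\Omega$ can be omitted. In fact, the second assertion fails for a non--Runge Fatou--Bieberbach domain in $\C^3$; see Remark \ref{sharp}. Besides copies of $\C^k$, the theorem covers the Runge copies of $\C^*\times\C$ in $\C^2$ (see \cite{FW}) and the parabolic basins studied in \cite{BT}, whatever their complex structure may be.

\medskip

\no The second assertion of Theorem \ref{thm2} has a dynamical consequence. A form of the density of stable manifolds in the Julia set of a H\'enon map survives even when there is no map at all.

\begin{thm}\label{thm3}
Let $\Omega\subsetneq\C^k$ be a parabolic Runge domain, for example a Runge Fatou--Bieberbach domain.
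\begin{enumerate}
\item[(i)] If $\partial\Omega$ is laminated by complex hypersurfaces, then the points whose leaf is dense in $\partial\Omega$ form a dense $G_\delta$ subset of $\partial\Omega$.
\item[(ii)] If $k=2$ and $\Omega$ has $C^2$--smooth boundary, then $\partial\Omega$ is a connected Levi--flat hypersurface with a dense leaf.
\end{enumerate}
\end{thm}

\no For basins without a uniform lower bound we obtain the following alternative.

\begin{cor}\label{cor4}
Let $\{F_n\}$ satisfy \eqref{upper}, and assume that $\Omega_{\{F_n\}}\neq\C^k$. Then either $\Omega_{\{F_n\}}$ is a Short $\C^k$, or the conclusions of Theorems \ref{thm2} and \ref{thm3} hold for it.
\end{cor}

\no Here is the idea behind Theorem \ref{thm2}. Suppose that the complement of $\Omega$ consists of two separate pieces. The Runge property provides a hypersurface which avoids a large compact part of $\Omega$ and has many sheets close to each piece. Taking a cube root along each of its two parts gives a branched covering with group $\Z_3*\Z_3$, in which the copies of that compact part are arranged along a tree. We show that a holomorphic function which is very small on one copy is almost as small, on a logarithmic scale, on the neighbouring copies. Inside a copy this is due to parabolicity. The passage from one copy to the next is Proposition \ref{crossing}, which is the heart of the matter. Since the tree grows exponentially, a dimension count produces a function that contradicts this propagation of smallness.

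\medskip

\no The dimension count is Siegel's classical argument \cite{Si}. The construction of holomorphic functions on coverings by $L^2$ methods is also well known; see Gromov--Henkin--Shubin \cite{GHS} and Brudnyi \cite{Br}. So is the principle that the size of a covering group governs Liouville properties; see Lyons--Sullivan \cite{LS} and Lin--Zaidenberg \cite{LZ}. No novelty is claimed for these steps. What we add is the covering associated with a disconnected boundary and the estimate across its branch locus.

\medskip

\no These results do not decide whether a Fatou--Bieberbach domain in $\C^k$ can have real analytic boundary. Nor do we know whether the full boundary of a {\it Short} $\C^k$, or of a non--Runge Fatou--Bieberbach domain in $\C^k$ (such domains exist by \cite{W2}), can be disconnected.

\section{Controlling holomorphic functions on a cyclic cover}

\no Plurisubharmonic functions are allowed to be identically $-\infty$. We begin with three elementary estimates. The first two are classical, and we include their proofs for convenience.

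\begin{lem}\label{two constants}
Let $\Omega$ be a connected complex manifold, $U\subset\subset\Omega$ a non--empty open set and $K\subset\Omega$ a compact set.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $\sup_Kv\le c\sup_Uv$ for every plurisubharmonic $v\le0$ on $\Omega$.
\item[(ii)] Suppose that $\Omega$ is parabolic and let $0<\delta<1$. If the domain $\Omega'\subset\subset\Omega$ is large enough, then $\sup_Kv\le(1-\delta)\sup_Uv$ for every plurisubharmonic $v\le0$ on $\Omega'$.
\end{enumerate}
\end{lem}

\begin{proof}
For a domain $\Omega'\supset U$, let $u_{\Omega'}$ be the upper semicontinuous regularization of the supremum of all plurisubharmonic $v\le0$ on $\Omega'$ with $v\le-1$ on $U$. It is plurisubharmonic, takes values in $[-1,0]$ and equals $-1$ on $U$. By the maximum principle $u_\Omega<0$, and (i) holds with $c=-\max_Ku_\Omega$.

As $\Omega'$ runs through an exhaustion of $\Omega$, the functions $u_{\Omega'}$ decrease to a bounded plurisubharmonic function on $\Omega$. If $\Omega$ is parabolic, this limit is the constant $-1$. By Dini's theorem for upper semicontinuous functions, the convergence is uniform on $K$. This gives (ii).
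\end{proof}

\no The next lemma is a form of the Milloux--Beurling estimate.

\begin{lem}\label{milloux}
There is an absolute constant $c>0$ with the following property. Let $v\le0$ be subharmonic on the unit disc and let $b>0$. If each circle $\{|\zeta|=t\}$ with $1/4\le t\le1/2$ contains a point where $v\le-b$, then $v\le-cb$ on $\{|\zeta|\le1/2\}$.
\end{lem}

\begin{proof}
We may assume that $v\not\equiv-\infty$. The Riesz representation reads
\[
v(\zeta)=v_0(\zeta)+\int g(\zeta,x)\,d\mu(x),\qquad g(\zeta,x)=\log\Big|\frac{\zeta-x}{1-\bar x\zeta}\Big|,
\]
where $v_0\le0$ is harmonic and $\mu\ge0$. Fix $\zeta_0$ with $|\zeta_0|\le1/2$. For $|\zeta|=t\le 1/2$ we have $v_0(\zeta)\ge9v_0(\zeta_0)$ by Harnack's inequality, and $g(\zeta,x)\ge g(t,|x|)$. There is an absolute constant $C$ such that
\[
4\int_{1/4}^{1/2}g(t,|x|)\,dt\ge-C(1-|x|),\qquad\text{while}\qquad g(\zeta_0,x)\le-\tfrac16(1-|x|).
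\]
Evaluating $v$ at the given point of each circle and averaging over $t$, we get
\[
-b\ge9v_0(\zeta_0)+6C\int g(\zeta_0,x)\,d\mu(x)\ge\max\{9,6C\}\,v(\zeta_0).\qedhere
\]
\end{proof}

\no Now put $\lambda=e^{2\pi i/3}$ and
\[
R=\{s\in\C:|\re s|<1,\ |\im s|<4\},\qquad\Sigma=\{(s,y)\in R\times\C:y^3=1-e^s\}.
\]

\begin{lem}\label{branch}
There is an absolute constant $c>0$ with the following property. Let $v\le0$ be subharmonic on $\Sigma$, let $b>0$, and assume that
\[
v(s,y)+v(s,\lambda y)+v(s,\lambda^2y)\le-b\quad\text{for all }(s,y)\in\Sigma.
\]
Then $v(s,y)\le-cb$ at all points of $\Sigma$ with $s\in i[-\pi,\pi]$.
\end{lem}

\begin{proof}
The only zero of $1-e^s$ in $R$ is the simple zero at $0$, so $1-e^s=s\,q(s)^3$ with $q$ holomorphic and zero--free on $R$. The map $\sigma\mapsto(\sigma^3,\sigma q(\sigma^3))$ identifies $\Sigma$ with the star--shaped domain $\{\sigma:\sigma^3\in R\}$, which contains the unit disc. In this coordinate, the hypothesis shows that the mean of $v$ over $\{|\sigma|=1/2\}$ is at most $-b/3$. Since $v\le0$, the Poisson formula gives $v\le-b/9$ on $\{|\sigma|<1/4\}$. Now apply Lemma \ref{two constants}(i) to the compact set $\{\sigma:\sigma^3\in i[-\pi,\pi]\}$.
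\end{proof}

\no Let $B(\rho)$ be the open ball of radius $\rho$ about the origin in $\C^k$, let $B=B(1)$, and for $0<r<1$ let
\[
T(r)=\{z\in\C^k:r\le\|z\|\le1,\ \re z_1\ge\|z\|/2\}.
\]
The following proposition transfers smallness from one sheet of a cover to all three. It is essential that $r$ does not depend on the function $P$.

\begin{prop}\label{crossing}
For every $0<\delta<1$ there is $r=r(k,\delta)\in(0,1)$ with the following property. Let $P$ be holomorphic near $\ov B$ and suppose that
\begin{enumerate}
\item[(a)] $|P(0)|>1$ and $|P|<1$ on $T(r)$,
\item[(b)] $dP\ne0$ at every point of $\Gamma=\{z\in\ov B:|P(z)|=1\}$.
\end{enumerate}
Then the following holds for all sufficiently large integers $A$. Let $F$ be a holomorphic function with $|F|\le1$ on the manifold
\[
Y=\{(z,y)\in B\times\C:y^3=1-P(z)^A\},
\]
and let $b>0$. If over each point of $T(r)\cap B$ there is at least one point of $Y$ where $|F|\le e^{-b}$, then $|F|\le e^{-(1-\delta)b}$ at all points of $Y$ over $B(r)$.
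\end{prop}

\begin{proof}
Let $0<r\le1/4$ be arbitrary for the moment. By (b), the implicit function theorem and compactness, there is $\eta>0$ such that every $z\in\Gamma\cap\ov{B(1/2)}$ admits a holomorphic map $\alpha_z:\{|s|<\eta\}\to z+B(r)$ with
\begin{equation}\label{discs}
\alpha_z(0)=z,\qquad P(\alpha_z(s))=P(z)e^s.
\end{equation}
Let $A\ge8/\eta$. Put $v=b^{-1}\log|F|$. For $z\in B$, let $w(z)$ be the maximum and $\tau(z)$ the sum of the values of $v$ at the three points over $z$, counted with multiplicity. Both functions are plurisubharmonic off the hypersurface $\{P^A=1\}$, and $e^w$, $e^\tau$ are continuous. Hence both are plurisubharmonic on $B$. Define
\[
m(\rho)=\sup_{B(\rho)}w,\qquad a(\rho)=\max\{1+m(\rho),0\}.
\]

\medskip

\no{\it Claim:} There is $c\in(0,1)$, depending only on $k$, such that $a(\rho/2)\le(1-c)a(\rho)$ whenever $4r\le\rho\le1$.

\medskip

\no Fix such a $\rho$. We may assume that $a=a(\rho)>0$. Put
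\[
v'=v-m(\rho),\qquad w'=w-m(\rho),\qquad\tau'=\tau-3m(\rho).
\]
These functions are $\le0$ over $B(\rho)$. Below, $c_1,c_2,c_3$ are positive constants depending only on $k$. They are independent of $\rho$ because the sets to which Lemma \ref{two constants}(i) is applied are dilates by $\rho$ of fixed sets.

\medskip

\no{\it Step 1:} Over each point of the open set
\[
U=\{z:\rho/4<\|z\|<\rho/2,\ \re z_1>\|z\|/2\}\subset T(r),
\]
one of the three values of $v'$ is at most $-1-m(\rho)=-a$. Thus $\tau'\le-a$ on $U$, and Lemma \ref{two constants}(i) on $B(\rho)$ gives
\begin{equation}\label{trace}
\tau'\le-c_1a\quad\text{on }B(3\rho/4).
\end{equation}

\medskip

\no{\it Step 2:} Let $z\in\Gamma\cap\ov{B(\rho/2)}$, and choose $s_0\in i[-\pi,\pi]$ with $e^{s_0}=P(z)^A$. Since $|s-s_0|<8$ on $R$, the map
\[
\iota(s)=\alpha_z\big((s-s_0)/A\big)
\]
is defined on $R$. It takes values in $B(3\rho/4)$, as $r\le\rho/4$. By \eqref{discs}, $\iota(s_0)=z$ and $P(\iota(s))^A=e^s$. Hence $(s,y)\mapsto(\iota(s),y)$ maps $\Sigma$ holomorphically into $Y$, and takes the fibre over $s$ onto the fibre over $\iota(s)$. In view of \eqref{trace}, Lemma \ref{branch} applies to the pull--back of $v'$. At $s=s_0$ it gives
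\begin{equation}\label{layer}
w'\le-c_2a\quad\text{on }\Gamma\cap\ov{B(\rho/2)}.
\end{equation}

\medskip

\no{\it Step 3:} Let $\xi$ be a unit vector with $\re\xi_1>1/2$, and let $1/4\le t\le1/2$. The circle $\{\rho\zeta\xi:|\zeta|=t\}$ contains the point $\rho t\xi\in T(r)$, where $|P|<1$. It also contains a point where $|P|>1$, by the maximum principle and the assumption $|P(0)|>1$. Therefore it meets $\Gamma$. By \eqref{layer} and Lemma \ref{milloux},
\[
w'(\rho\zeta\xi)\le-c_3a\quad\text{for }|\zeta|\le1/2.
\]
As $\xi$ varies, these discs cover $U$. A second application of Lemma \ref{two constants}(i) gives $w'\le-ca$ on $B(\rho/2)$, i.e., $m(\rho/2)\le m(\rho)-ca$. This proves the claim.

\medskip

\no The constant $c$ does not depend on $r$. So choose $J\ge1$ with $(1-c)^J\le\delta$, and take $r=2^{-J-1}$. Since $a(1)\le1$, the claim for $\rho=1,1/2,\dots,2^{1-J}$ yields $a(2^{-J})\le\delta$. In particular $w\le-(1-\delta)$ on $B(r)$.
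\end{proof}

\section{Proof of Theorem \ref{thm2} and Theorem \ref{thm1}}

\no We will use two standard facts. The first is Stein's theorem \cite{Ste} that an unbranched covering of a Stein manifold is Stein. The second is the $L^2$ estimate of H\"ormander and Demailly \cite{D}, in the following form.

\medskip

\no{\it Let $Z$ be a Stein manifold with a K\"ahler form $\beta$ and volume form $dV$. Let $\psi$ be locally the sum of a smooth function and a plurisubharmonic function, with $i\partial\bar\partial\psi+\mathrm{Ric}(\beta)\ge\beta$. If $\alpha$ is a $\bar\partial$--closed $(0,1)$--form with $\int_Z|\alpha|^2e^{-\psi}dV<\infty$, then $\alpha=\bar\partial u$ for a function $u$ with $\int_Z|u|^2e^{-\psi}dV<\infty$.}

\medskip

\no We first treat the complement of $\Omega$, under a hypothesis that is slightly weaker than the Runge property.

\begin{prop}\label{main}
Let $X$ be a connected Stein manifold of dimension $k$ and let $\Omega\subset X$ be a parabolic domain. Assume that the $\Ocal(X)$--convex hull of every compact subset of $\Omega$ is disjoint from $\partial\Omega$. Then $X\setminus\Omega$ is connected.
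\end{prop}

\begin{proof}
Suppose that $X\setminus\Omega$ is the disjoint union of two non--empty closed sets $E_1$ and $E_2$. Throughout the proof, $\nu\in\{1,2\}$.

\medskip

\no{\it Step 1: Two boundary points.} The set $E_\nu$ meets $\partial\Omega$, for otherwise it would be open and closed in $X$. Take a coordinate neighbourhood of a point of $E_\nu\cap\partial\Omega$ that misses $E_{3-\nu}$, the two neighbourhoods being disjoint. Pick a point of $\Omega$ very close to this boundary point, and consider the largest open coordinate ball in $\Omega$ centred there. Its boundary contains a point $p_\nu\in E_\nu\cap\partial\Omega$.

After a translation, a unitary map and a large dilation of the coordinates, we may assume that $p_\nu=0$, that the chart contains the closed unit ball, and that the ball just chosen is $\{\|z\|^2<2t\re z_1\}$ with $t>1$. We denote by $B_\nu$, $B_\nu(r)$ and $T_\nu(r)$ the sets of Section 2 in this chart. Then $T_\nu(r)\subset\Omega$ for every $r>0$.

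Fix $0<\delta<1$ so small that
\begin{equation}\label{delta}
2(1-\delta)^{2k}>1,
\end{equation}
and let $r=r(k,\delta)$ be given by Proposition \ref{crossing}. Choose a coordinate ball $D_\nu$ such that the concentric ball $2D_\nu$ of twice the radius is relatively compact in $\Omega\cap B_\nu(r)$. Let $x_0$ be the centre of $D_1$, and put
\[
S=T_1(r)\cup T_2(r)\cup\ov{2D_1}\cup\ov{2D_2}.
\]
This is a compact subset of $\Omega$. By Lemma \ref{two constants}(ii), there is a domain $\Omega'$ with $S\subset\Omega'\subset\subset\Omega$ such that
\begin{equation}\label{inside}
\sup_Sv\le(1-\delta)\sup_{D_\nu}v\qquad(\nu=1,2)
\end{equation}
for every plurisubharmonic $v\le0$ on $\Omega'$. This is the only place where parabolicity is used.

\medskip

\no{\it Step 2: The branch locus.} Choose open sets $W\subset\subset W'\subset\subset X$ such that $W'$ is Stein and $W$ contains $\ov{\Omega'}\cup\ov{B_1}\cup\ov{B_2}$. Let $\chi:X\to[0,1]$ be continuous, with $\chi=0$ on $E_1\cup\ov{B_1}$ and $\chi=1$ on $E_2\cup\ov{B_2}$. Then
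\[
L=\ov{\Omega'}\cup\big(\ov{W'}\cap\{1/3\le\chi\le2/3\}\big)
\]
is a compact subset of $\Omega$. By hypothesis, its hull $\widehat L$ contains neither $p_1$ nor $p_2$. The set $\widehat L\cup\{p_1,p_2\}$ is $\Ocal(X)$--convex, so the Oka--Weil theorem gives $P\in\Ocal(X)$ with
\[
|P|<1\text{ on }L,\qquad|P(p_1)|>1,\qquad|P(p_2)|>1.
\]
By Sard's theorem, after multiplying $P$ by a constant close to $1$, we may assume that $dP\ne0$ on $\{|P|=1\}$. Fix an integer $A$ so large that Proposition \ref{crossing} applies to $P$ on both $B_1$ and $B_2$. Put
\[
h=1-P^A,\qquad H=\{h=0\}.
\]
Note that $dh\ne0$ on $H$.

\medskip

\no{\it Step 3: The covering.} Let
\[
V_1=W'\cap\{\chi<2/3\},\qquad V_2=W'\cap\{\chi>1/3\},\qquad O=W'\cap\{|P|<1\}.
\]
Then $W'=V_1\cup V_2$ and $B_\nu\subset V_\nu$, while $O$ contains both $V_1\cap V_2$ and $\Omega'$. On $O$ we have $\re h>0$, so $h$ has a principal cube root $y_0$ there. Consider the free product
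\[
G=\langle a_1,a_2\mid a_1^3=a_2^3=e\rangle
\]
with the discrete topology, and the manifolds
\[
Y_\nu=\{(x,y)\in V_\nu\times\C:y^3=h(x)\}.
\]
Let $\widetilde Y_\nu$ be the quotient of $G\times Y_\nu$ by the identifications $(ga_\nu,x,y)\sim(g,x,\lambda y)$. It is a disjoint union of copies of $Y_\nu$, one for each coset of $\langle a_\nu\rangle$. The map $(g,x)\mapsto[g,x,y_0(x)]$ identifies $G\times(O\cap V_\nu)$ with the part of $\widetilde Y_\nu$ over $O\cap V_\nu$. In particular, the parts of $\widetilde Y_1$ and $\widetilde Y_2$ over $V_1\cap V_2$ are both identified with $G\times(V_1\cap V_2)$. Gluing them together, we obtain a complex manifold $\widetilde Y$ and a holomorphic map $\pi:\widetilde Y\to W'$. The space $\widetilde Y$ is Hausdorff because $\pi^{-1}(V_\nu)=\widetilde Y_\nu$. The following properties are immediate from the construction.
\begin{enumerate}
\item[(i)] $G$ acts holomorphically on $\widetilde Y$ by left multiplication and preserves the fibres of $\pi$. We have $\pi^{-1}(O)=G\times O$, with the obvious action.
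\item[(ii)] $\pi$ is an unbranched covering over $W'\setminus H$.
\item[(iii)] For $g\in G$, the holomorphic map $Y_\nu\to\widetilde Y$ given by $(x,y)\mapsto[g,x,y]$ sends $(x,\lambda^ly_0(x))$ to $(ga_\nu^l,x)$ for $x\in O\cap V_\nu$ and $l=0,1,2$.
\end{enumerate}

\medskip

\no{\it Step 4: There is a bounded holomorphic function $f$ on $\pi^{-1}(W)$ such that $f(e,x_0)=1$ and $f(g,x_0)=0$ for all $g\ne e$.}

\medskip

\no The manifold $W'\setminus H$ is Stein. By (ii), so is every component of $Z=\pi^{-1}(W'\setminus H)$. Let $\varphi$ be a smooth strictly plurisubharmonic function on $X$ and let $\beta=i\partial\bar\partial\varphi$. Let $\theta\ge0$ be a smooth function with compact support in $2D_1$ that equals $1$ on $D_1$. Since $W'$ is relatively compact, for a large constant $C$ the function
\[
\psi=C\varphi+k\,\theta\log\|z-x_0\|^2
\]
satisfies $i\partial\bar\partial\psi+\mathrm{Ric}(\beta)\ge\beta$ on $W'$. It is bounded above there. We pull $\beta$ and $\psi$ back to $Z$.

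Let $\theta_e$ be the function on $Z$ that equals $\theta\circ\pi$ on $\{e\}\times2D_1$ and vanishes elsewhere. The form $\bar\partial\theta_e$ has compact support, and $\psi$ is smooth near this support. So there is $u$ with $\bar\partial u=\bar\partial\theta_e$ and $\int_Z|u|^2e^{-\psi}dV<\infty$. On each ball $\{g\}\times D_1$ the function $u$ is holomorphic, and $e^{-\psi}$ is not integrable at the centre. Hence $u(g,x_0)=0$ for all $g$. Thus $f_0=\theta_e-u$ is holomorphic on $Z$, belongs to $L^2(Z,dV)$, and takes the required values over $x_0$.

Cover $\ov W$ by finitely many charts. As $h$ is Lipschitz in these, there is $\epsilon>0$ such that every $x\in W\setminus H$ is the centre of a coordinate ball of radius $\epsilon|h(x)|$ contained in $W'\setminus H$. This ball lifts biholomorphically through every point of $\pi^{-1}(x)$. The mean value inequality for $|f_0|^2$ therefore gives $|f_0|\le C'|h\circ\pi|^{-k}$ on $\pi^{-1}(W\setminus H)$. It follows that
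\[
f=\big(h\circ\pi/h(x_0)\big)^kf_0
\]
is bounded there. By Riemann's extension theorem it extends holomorphically to $\pi^{-1}(W)$, as required. Put $M=\sup_{\pi^{-1}(W)}|f|$.

\medskip

\no{\it Step 5: Propagation of smallness.} Let $F$ be any holomorphic function on $\pi^{-1}(W)$ with $|F|\le1$. For $g\in G$, put
\[
\mu(g)=\sup_{\{g\}\times S}\log|F|\le0.
\]
We claim that
\begin{equation}\label{step}
\mu(ga_\nu^l)\le(1-\delta)^2\mu(g)\qquad(g\in G,\ \nu=1,2,\ l=1,2).
\end{equation}
There is nothing to prove if $\mu(g)=0$. Otherwise, let $b>0$ be a real number with $\mu(g)\le-b$. Pull $F$ back to the part of $Y_\nu$ over $B_\nu$ by the map in (iii). The resulting function has modulus at most $e^{-b}$ at $(x,y_0(x))$ for all $x\in T_\nu(r)\cap B_\nu$. By Proposition \ref{crossing}, its modulus is at most $e^{-(1-\delta)b}$ at all points over $B_\nu(r)$. By (iii) again,
\[
\log|F|\le-(1-\delta)b\quad\text{on }\{ga_\nu^l\}\times D_\nu.
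\]
Now apply \eqref{inside} to $\log|F|$ on $\{ga_\nu^l\}\times\Omega'$. We get $\mu(ga_\nu^l)\le-(1-\delta)^2b$, which proves \eqref{step}.

\medskip

\no{\it Step 6: Counting.} All the objects above are now fixed. Let $j\ge1$ be an integer and let $n=kj+1$. Let $G_n$ be the set of alternating products
\[
a_1^{l_1}a_2^{l_2}a_1^{l_3}\cdots
\]
with $n$ factors and all exponents in $\{1,2\}$. These are distinct elements of the free product, so $G_n$ has $2^n$ elements. On the other hand, the number of monomials of degree less than $2^j$ in $k$ variables is at most $2^{kj}<2^n$. Hence there are complex numbers $c_g$, $g\in G_n$, with $\max|c_g|=1$ such that
\[
F=\frac1{2^nM}\sum_{g\in G_n}c_g\,f\circ g^{-1}
\]
vanishes to order at least $2^j$ at $(e,x_0)$.

Clearly $|F|\le1$ on $\pi^{-1}(W)$. The Schwarz lemma on $\{e\}\times2D_1$ gives $\log|F|\le-2^j\log2$ on $\{e\}\times D_1$. By \eqref{inside},
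\[
\mu(e)\le-(1-\delta)\,2^j\log2.
\]
Choose $g\in G_n$ with $|c_g|=1$. By Step 4, $|F(g,x_0)|=1/(2^nM)$. Applying \eqref{step} $n$ times, we obtain
\[
-\log(2^nM)\le\mu(g)\le(1-\delta)^{2n}\mu(e)\le-(1-\delta)^{2n+1}\,2^j\log2,
\]
i.e.,
\[
(1-\delta)^3\big(2(1-\delta)^{2k}\big)^j\log2\le(kj+1)\log2+\log M.
\]
By \eqref{delta}, the left side grows exponentially in $j$, whereas the right side grows linearly. This contradiction completes the proof.
\end{proof}

\no In a general Stein manifold, a domain with connected complement may have disconnected boundary. To deal with this we pass to an infinite cyclic covering.

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\partial\Omega$ is the disjoint union of non--empty closed sets $A_1$ and $A_2$, and let $N_1,N_2$ be disjoint open neighbourhoods of them. The open sets
\[
U=\Omega\cup N_1\cup N_2,\qquad U'=(X\setminus\ov\Omega)\cup N_1\cup N_2
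\]
cover $X$, and $U\cap U'=N_1\cup N_2$. Take copies $U_n$ of $U$ and $U'_n$ of $U'$ for $n\in\Z$. Glue $U_n$ to $U'_n$ along $N_1$, and to $U'_{n+1}$ along $N_2$. This defines an unbranched covering of $X$, with projection $q$. Let $\Omega_0$ be the copy of $\Omega$ in $U_0$, and let $\widehat X$ be the component of the covering that contains $\Omega_0$. Then $\widehat X$ is Stein and $\Omega_0$ is parabolic.

Let $K\subset\Omega_0$ be compact. Pulling back holomorphic functions from $X$, we see that $q$ maps the $\Ocal(\widehat X)$--hull of $K$ into the $\Ocal(X)$--hull of $q(K)$, and hence into $\Omega$. Since $\Omega_0$ is open and closed in $q^{-1}(\Omega)$, the hull of $K$ misses $\partial\Omega_0$. By Proposition \ref{main}, $\widehat X\setminus\Omega_0$ is connected.

However, the open sets
\[
\bigcup_{n<0}U_n\cup\bigcup_{n\le0}U'_n\qquad\text{and}\qquad\bigcup_{n>0}U_n\cup\bigcup_{n\ge1}U'_n
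\]
are disjoint. They cover $\widehat X\setminus\Omega_0$, because $U_0\setminus\Omega_0\subset U'_0\cup U'_1$. The first contains the copy of $A_1$ in $U_0$ and the second contains the copy of $A_2$, and both copies lie in $\partial\Omega_0$. This is a contradiction, so $\partial\Omega$ is connected.

Finally, let $X'$ be a Stein open set with $\Omega\subset X'\subset X$. Hulls with respect to $\Ocal(X')$ are contained in hulls with respect to $\Ocal(X)$, so $\Omega$ is Runge in $X'$. Its boundary in $X'$ is $\partial\Omega\cap X'$, which is therefore connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $\C^k$ is parabolic, the first assertion follows from Theorem \ref{thm2} and Proposition \ref{main}. The basins in the second assertion are biholomorphic to $\C^k$ by \cite{RR} and \cite{BV}. Each is an increasing union of preimages of a ball under automorphisms of $\C^k$. So each of its compact subsets lies in the preimage of a smaller closed ball, which is polynomially convex. Thus these basins are Runge.
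\end{proof}

\begin{rem}\label{sharp}
The strip $\{0<\re z_1<1\}$ is Runge but not parabolic. The domain $\{z_1\ne0,1\}$ is pseudoconvex and parabolic but not Runge. Both have disconnected boundary.

The Runge hypothesis in Theorem \ref{thm2} is needed even for Fatou--Bieberbach domains. Let $Q=\{xy=z(z^2-1)\}\subset\C^3$, a smooth surface. The map
\[
(x,t)\mapsto\big(x,\ t(x^2t^2-1),\ xt\big)
\]
is a biholomorphism from $\C^2$ onto the complement $Q_0$ of the two disjoint lines $\{x=0,\ z=\pm1\}$ in $Q$. By a theorem of Forstneri\v c--Wold \cite[Theorem 1.1]{FW}, the normal bundle of a closed complex submanifold of positive codimension in $\C^k$, $k\ge2$, is biholomorphic to a domain in $\C^k$. The normal bundle of $Q$ is trivial, so there is a Stein domain $X'\subset\C^3$ biholomorphic to $Q\times\C$. The image $\Omega$ of $Q_0\times\C$ is a Fatou--Bieberbach domain in $\C^3$, and $\partial\Omega\cap X'$ has two components.
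\end{rem}

\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor4}}

\no Recall that a closed subset of $\C^k$ is laminated by complex hypersurfaces if it is covered by compatible flow boxes whose plaques are complex hypersurfaces. A subset is \emph{saturated} if it is a union of leaves. The saturation of an open set is open, and consequently the closure of a saturated set is saturated. We need the following well--known fact.

\begin{lem}\label{pseudoconcave}
Let $E\subset\C^k$ be closed. Suppose that through each point of $E$ there passes a germ of a complex hypersurface contained in $E$. Then $\C^k\setminus E$ is pseudoconvex, and hence Stein.
\end{lem}

\begin{proof}
For a vector $\xi\ne0$ and $x\notin E$, let $d(x)=\inf\{|\zeta|:x+\zeta\xi\in E\}$. It suffices to show that the upper semicontinuous function $-\log d$ is plurisubharmonic for every $\xi$. Fix $x$ with $d(x)<\infty$, and choose $\zeta_0$ with $|\zeta_0|=d(x)$ and $x+\zeta_0\xi\in E$. Let $\{\phi=0\}\subset E$ be a hypersurface germ through this point. The function $\zeta\mapsto\phi(x+\zeta\xi)$ has no zeros with $|\zeta|<|\zeta_0|$, so it vanishes at $\zeta_0$ to a finite order $m$. For $x'$ near $x$, the product $\Pi(x')$ of the $m$ zeros of $\zeta\mapsto\phi(x'+\zeta\xi)$ near $\zeta_0$ is holomorphic and non--zero. We have
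\[
-\log d(x')\ge-\tfrac1m\log|\Pi(x')|,
\]
with equality at $x'=x$. As the right side is pluriharmonic, $-\log d$ satisfies the sub--mean value inequality at $x$ on all small complex discs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(i) Let $M_1$ be a non--empty, relatively open, saturated subset of $\partial\Omega$.

\medskip

\no{\it Claim:} $M_1$ is dense in $\partial\Omega$.

\medskip

\no If not, then $M_2=\partial\Omega\setminus\ov{M_1}$ is also non--empty, relatively open and saturated. The set $E=\partial\Omega\setminus(M_1\cup M_2)$ is closed and saturated. By Lemma \ref{pseudoconcave}, $X'=\C^k\setminus E$ is a Stein open set containing $\Omega$. But $\partial\Omega\cap X'=M_1\cup M_2$ is disconnected, contrary to Theorem \ref{thm2}. This proves the claim.

\medskip

\no Now take a countable base of non--empty open subsets of $\partial\Omega$. A point has a dense leaf exactly when it belongs to the saturation of each of them. These saturations are open and dense, so (i) follows from Baire's theorem.

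\medskip

\no(ii) The domain $\Omega$ is pseudoconvex, since it is holomorphically convex. Suppose that its Levi form is positive at some $p\in\partial\Omega$. Then the Levi polynomial $\ell$ at $p$ of a strictly plurisubharmonic local defining function satisfies $\ell(p)=0$ and $\re\ell\le-c\|z-p\|^2$ on $\ov\Omega$ near $p$, with $c>0$. For small $\epsilon>0$, the function equal to $\max\{\re\ell,-\epsilon\}$ near $p$ and to $-\epsilon$ elsewhere is bounded, plurisubharmonic and non--constant on $\Omega$. This contradicts parabolicity. Hence $\partial\Omega$ is Levi--flat, and by the Frobenius theorem it is foliated by Riemann surfaces. It remains to apply (i) and Theorem \ref{thm2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
By \eqref{upper}, the basin is the increasing union of the biholomorphic balls $F(n)^{-1}(B)$. As in the proof of Theorem \ref{thm1}, it is a Runge domain. The maps $F(n)$, and hence their derivatives, tend to $0$ locally uniformly on the basin, so its Kobayashi metric vanishes identically. Therefore, if the basin is not a {\it Short} $\C^k$, then it is parabolic, and Theorems \ref{thm2} and \ref{thm3} apply.
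\end{proof}

\end{document}
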